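\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\tr}{tr}
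\DeclareMathOperator{\sgn}{sgn}
\title[Metrics with No Closed Locally Minimizing Hypersurfaces]{H\"older Metrics with No Closed\\ Locally Area-Minimizing Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed minimal hypersurfaces for Riemannian metrics of low regularity. On the sphere of dimension $3\leq n+1\leq 7$ we construct metrics, of class $C^{1,\alpha}$ for every $\alpha<1$ and arbitrarily close to the round one, which have no closed locally area-minimizing hypersurface. With minimality understood in this sense, the existence theorem of Almgren and Pitts therefore does not extend to H\"older metrics. The first derivatives of the metric may be given any modulus of continuity weaker than Lipschitz, and this is sharp. The construction rests on an anti-maximum principle for the Jacobi operator and on compactness of stable laminations.
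\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finding closed minimal hypersurfaces in a closed Riemannian manifold is one of the basic existence problems of the geometric calculus of variations. When the topology offers nothing to minimize, as on a sphere, one has to look for saddle points of area. The min-max theory of Almgren \cite{almgren} and Pitts \cite{pitts}, completed by Schoen and Simon \cite{schoensimon}, produces a closed embedded minimal hypersurface for every smooth metric in dimensions $3\leq n+1\leq 7$. There are in fact infinitely many, as Yau had conjectured (see \cite{marquesneves, imn, song}).

For a smooth metric, a hypersurface has zero mean curvature exactly when its small pieces have least area. Only the second description keeps its meaning when the metric is not differentiable. It is how geodesics are defined in length spaces, and how minimal boundaries are defined in spaces with Ricci curvature bounded below \cite{mondinosemola}. For H\"older continuous metrics the local theory of such hypersurfaces is well understood. Simmons \cite{simmons} showed that the Plateau problem is solvable and that minimizers have H\"older continuous normals up to ambient dimension seven. It is natural to ask whether the global existence theorem holds as well. Questions of this kind, for other singular ambient spaces, are raised by Mazurowski and Wang in \cite{mazurowskiwang}. To our knowledge the answer was not known even for metrics of class $C^{1,\alpha}$ on $\mathbb{S}^3$.

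In this paper we show that the answer is negative. The terms in the following statement are defined in Section \ref{sec:prelim}.

\begin{theorem}[Non-existence of closed local minimizers]\label{thm:main}
Let $(M,g_0)$ be a closed connected smooth Riemannian manifold of dimension $3\leq n+1\leq 7$ with positive Ricci curvature and $H_1(M;\Z_2)=0$. Let $\omega$ be a modulus of continuity with $\omega(r)/r\to\infty$ as $r\to0^+$, and let $\eta>0$. There is a function $h$, belonging to $W^{2,p}(M)$ for every $p<\infty$ and satisfying $\|h\|_{C^{1,\omega}}<\eta$, such that the following hold for the metric $g=e^{2h}g_0$:
\begin{enumerate}
\item[(i)] no closed embedded minimal hypersurface minimizes area in a neighborhood of any of its points;
\item[(ii)] there is no closed locally area-minimizing hypersurface;
\item[(iii)] there is no nonzero locally mass-minimizing integral $n$-cycle.
\end{enumerate}
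\end{theorem}

The theorem applies to the round spheres $\mathbb{S}^3,\dots,\mathbb{S}^7$, and the metric $g$ is of class $C^{1,\alpha}$ for every $\alpha<1$. Statement (i) shows that the failure is not confined to a few exceptional points of a hypersurface. The homological assumption cannot be dropped, and so we obtain a complete answer for manifolds carrying positive Ricci curvature.

\begin{corollary}[Topological characterization]\label{cor:top}
Let $M$ be a closed connected manifold of dimension $3\leq n+1\leq7$ which admits a metric of positive Ricci curvature, and let $\alpha\in(0,1)$. Every $C^{0,\alpha}$ metric on $M$ has a closed locally area-minimizing hypersurface if and only if $H_1(M;\Z_2)\neq0$. The same is true with $C^{1,\alpha}$ in place of $C^{0,\alpha}$.
\end{corollary}

The condition on $\omega$ cannot be dropped either. If it fails, then $C^{1,\omega}=C^{1,1}$, and the next result shows that Theorem \ref{thm:main} becomes false for generic $g_0$. It also shows that for such $g_0$ and small $\eta$ the metric in Theorem \ref{thm:main} does have closed hypersurfaces of zero mean curvature. It is their local minimality which is lost.

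\begin{theorem}[Sharpness of the modulus]\label{thm:sharp}
Let $M$ be closed, with $3\leq n+1\leq 7$ and $H_1(M;\Z_2)=0$, and let $g_0$ be a smooth bumpy metric. Every $C^1$ metric $g$ which is sufficiently close to $g_0$ in $C^1$ has a closed embedded minimal hypersurface. If $g$ is of class $C^{1,1}$, this hypersurface is locally area-minimizing.
\end{theorem}

The closest earlier results concern curves. Hartman and Wintner \cite{hartmanwintner} found metrics of class $C^{1,\alpha}$ with a solution of the geodesic equation that is not locally shortest (see \cite{samann} for a survey). Gruber \cite{gruber} proved that a typical convex surface in $\R^3$, in the sense of Baire category, has no closed geodesic. We do not know of an earlier non-existence result for hypersurfaces of dimension $n\geq 2$.

A geodesic is destroyed by placing a small cone point on it. For $n\geq2$ a point has zero capacity, and a perturbation near one point should only be expected to displace a minimal hypersurface, so a different mechanism is needed. Given an unstable minimal hypersurface $\Sigma$, we change the metric in a thin layer around $\Sigma$ in two ways. We first raise the spectrum of the Jacobi operator until a negative eigenvalue is very close to zero. We then lower the metric in many small pits next to $\Sigma$, so that near any of its points $\Sigma$ can save area by dipping into a pit. The first change ensures that no minimal hypersurface close to $\Sigma$ actually enters the pits. This is an instance of the anti-maximum principle of Cl\'ement and Peletier \cite{clement}: near resonance, a solution responds to a force by moving against it.

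We repeat this step countably many times. The danger is that some step creates a stable hypersurface, perhaps of enormous area, which later steps could not remove. We exclude this by preserving the absence of stable minimal laminations. Here we rely on the stability of limit leaves, due to Meeks, P\'erez, and Ros \cite{mpr}, and on the stable Bernstein theorem. In dimensions $n+1=6$ and $n+1=7$ the latter is the content of the preprints \cite{mazet} and \cite{hongliwang}. We do not treat $n+1\geq 8$, where that theorem is false.

The paper is arranged as follows. Section \ref{sec:prelim} fixes the definitions and states the results we quote. Section \ref{sec:lam} introduces admissible metrics and shows that positive Ricci curvature implies admissibility. In Section \ref{sec:model} we solve a semilinear model problem on a single hypersurface, Proposition \ref{prop:model}, and in Section \ref{sec:pert} we turn its solution into a perturbation of the metric, Proposition \ref{prop:step}. Section \ref{sec:iter} contains the iteration and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:top}. We prove Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

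\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $3\leq n+1\leq7$. Except in the proof of Corollary \ref{cor:top} we assume $H_1(M;\Z_2)=0$, so that every closed embedded hypersurface is two-sided and every line field on $M$ is orientable. We write $B(x,r)$ for the open balls of a fixed smooth metric $g_0$, and we compute norms of functions and metrics on $M$ in a fixed finite atlas.

A \textbf{modulus of continuity} is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ which vanishes only at $0$. Note that $r/\omega(r)$ is nondecreasing. We set
\begin{align}
\|h\|_{C^{1,\omega}}=\|h\|_{C^1}+\sup_{x\neq x'}\frac{|Dh(x)-Dh(x')|}{\omega(|x-x'|)}.
\end{align}

\subsection{Notions of minimality}

For a continuous metric $g$ we denote by $P_g(E;U)$ the perimeter of a set $E$ in an open set $U$, and by $\p E$ the support of its perimeter measure. The area of a $C^1$ hypersurface $\Gamma$ is denoted by $|\Gamma|_g$.

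\begin{definition}[Closed locally area-minimizing hypersurface]
A nonempty closed set $\Gamma\subset M$ is a \textbf{closed locally area-minimizing hypersurface} if each of its points has an open neighborhood $U$ and a set $E$ of finite perimeter such that $\Gamma\cap U=\p E\cap U$ and $P_g(E;U)\leq P_g(F;U)$ whenever $E\Delta F\Subset U$.
\end{definition}

In a chart, $P_g$ is the integral of $\la a(x)\nu,\nu\ra^{1/2}$ over the reduced boundary, where $a=(\det g)g^{-1}$ and $\nu$ is the Euclidean normal. The following is therefore a special case of \cite[Theorem 1.1]{simmons}.

\begin{theorem}[Regularity for H\"older metrics]\label{thm:simmons}
If $g$ is H\"older continuous and $n+1\leq7$, then every closed locally area-minimizing hypersurface is a closed embedded $C^1$ hypersurface.
\end{theorem}

For $C^1$ hypersurfaces we use a weaker notion, which makes Theorem \ref{thm:main}(i) stronger.

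\begin{definition}[Minimal hypersurfaces]
A closed embedded $C^1$ hypersurface $\Gamma$ \textbf{minimizes area in} an open set $U$ if $|\Psi(\Gamma)|_g\geq|\Gamma|_g$ for every smooth diffeomorphism $\Psi$ of $M$ which is the identity outside a compact subset of $U$. If $g$ is of class $C^1$, we call $\Gamma$ \textbf{minimal} if its first variation vanishes along all smooth vector fields.
\end{definition}

By elliptic regularity, a minimal hypersurface is of class $C^2$ if $g\in C^{1,\alpha}$, and it is smooth if $g$ is smooth.

\subsection{The Jacobi operator and conformal changes}

Let $g$ be smooth and let $\Sigma$ be a complete two-sided minimal hypersurface with unit normal $\nu$ and bounded second fundamental form $A$. Its \textbf{Jacobi operator} and \textbf{index form} are
\begin{align}
L=\Delta+q,\qquad Q(u)=\int_\Sigma|\nabla u|^2-qu^2,\qquad\text{where } q=|A|^2+\Ric(\nu,\nu).
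\end{align}
We call $\Sigma$ \textbf{stable} if $Q\geq0$ on compactly supported functions. A one-sided hypersurface is called stable if its two-sided double cover is stable.

If $U$ is a function on $\Sigma$ with small $C^1$ norm, its \textbf{graph} is $\Sigma_U=\{\exp_y(U(y)\nu(y)):y\in\Sigma\}$. The mean curvature of the graph is
\begin{align}\label{eq:H}
H=-LU+\cR(U),\qquad|\cR(U)|\leq C(|U|+|\nabla U|)(|U|+|\nabla U|+|\nabla^2U|).
\end{align}
If $\Sigma$ is closed, we also have
\begin{align}\label{eq:area}
|\Sigma_U|_g=|\Sigma|_g+\tfrac12Q(U)+O(\|U\|_{C^1}^3).
\end{align}

For a smooth function $f$, the area of a hypersurface $\Gamma$ in the metric $e^{2f/n}g$ is $\int_\Gamma e^f$, where the integral is taken with respect to $g$. Hence $\Gamma$ is minimal in this metric exactly when
\begin{align}\label{eq:fmin}
H+\la\nabla f,\nu\ra=0,
\end{align}
and it is then stable exactly when
\begin{align}\label{eq:fstab}
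\int_\Gamma\Big(|\nabla\varphi|^2-\big(|A|^2+\Ric(\nu,\nu)-\nabla^2f(\nu,\nu)\big)\varphi^2\Big)e^f\geq0
\end{align}
for all test functions $\varphi$. All quantities in \eqref{eq:fmin} and \eqref{eq:fstab} are computed in $g$.

A smooth metric is \textbf{bumpy} if no closed minimal hypersurface has a nontrivial Jacobi field. We use two further results from the literature.

\begin{theorem}[Bumpy metrics, {\cite[Theorem 2.1 and Section 3]{white}}]\label{thm:bumpy}
Bumpy metrics are $C^\infty$-dense in every smooth conformal class on $M$.
\end{theorem}

\begin{theorem}[Stable Bernstein theorem]\label{thm:bernstein}
If $2\leq n\leq6$, every complete, connected, two-sided, stable minimal hypersurface immersed in $\R^{n+1}$ is a hyperplane.
\end{theorem}

This was proved for $n=2$ in \cite{docarmopeng, fcs, pogorelov}, and for $n=3,4,5,6$ in \cite{chodoshli}, \cite{clms}, \cite{mazet}, and \cite{hongliwang}, respectively.

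\subsection{Convergence of metrics and hypersurfaces}

Our perturbations are small in $C^1$ but only bounded in $C^2$. We say that smooth metrics $g_k$ \textbf{converge tamely} to a smooth metric $g$ if $g_k\to g$ in $C^1$ and $\sup_k\|g_k\|_{C^2}<\infty$.

\begin{remark}[Schauder estimates]\label{rem:schauder}
Along a tamely converging sequence, the minimal graph equations are quasilinear with uniformly Lipschitz coefficients. By Schauder theory \cite{gt}, a family of $g_k$-minimal graphs which is bounded in $C^2$ is locally bounded in $C^{2,1/2}$. In particular it is locally precompact in $C^2$, and its limits are $g$-minimal.
\end{remark}

Fix a smooth embedding of $M$ in some Euclidean space. For $j\in\mathbb{N}$ let $\cC_j$ be the class of closed connected embedded $C^1$ hypersurfaces $\Gamma\subset M$ such that
\begin{align}
\dist(x'-x,T_x\Gamma)\leq j|x'-x|^2\qquad\text{for all }x,x'\in\Gamma.
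\end{align}
The classes $\cC_j$ increase with $j$, and every closed connected embedded $C^2$ hypersurface belongs to one of them. A member of $\cC_j$ has reach at least $1/(2j)$ \cite[Theorem 4.18]{federer}. In balls of a fixed radius centered on it, it is therefore a single graph with a uniform $C^{1,1}$ bound. Hence $\cC_j$ is compact with respect to $C^1$ convergence with multiplicity one.

\section{Stable Laminations and Admissible Metrics}\label{sec:lam}

In this section we single out the property of the metric which our iteration will preserve. All metrics here are smooth.

\subsection{Admissible metrics}

A \textbf{minimal lamination} is a nonempty closed set $\cL\subset M$ which is a disjoint union of complete, connected, injectively immersed minimal hypersurfaces, its \textbf{leaves}, with uniformly bounded second fundamental forms. Near each of its points, $\cL$ is a union of disjoint graphs over a common disk, the \textbf{plaques}. The Harnack inequality, applied to the difference of two plaques, shows that the tangent plane is a Lipschitz function on $\cL$ (see \cite{solomon} and \cite[Theorem A]{backus}). A \textbf{limit leaf} is a leaf whose plaques are limits of other plaques. A lamination is \textbf{stable} if all of its leaves are stable.

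\begin{theorem}[Limit leaves, {\cite[Theorem 1, Remark 1, Corollary 1]{mpr}}]\label{thm:mpr}
The union of the limit leaves of a minimal lamination is closed, and every limit leaf is stable.
\end{theorem}

\begin{definition}[Admissible metric]
A smooth metric on $M$ is \textbf{admissible} if it has no stable minimal lamination.
\end{definition}

\begin{lemma}[Laminations of admissible metrics]\label{lem:finite}
If $g$ is admissible, every minimal lamination is a finite union of closed embedded unstable hypersurfaces.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:mpr} there are no limit leaves. Every point of the lamination thus has a neighborhood which meets only one plaque, and so the lamination is a closed embedded hypersurface. Each of its components is itself a minimal lamination, hence is unstable.
\end{proof}

The next proposition provides the starting point of the iteration. Its first case adapts the Liouville argument for integrable superharmonic functions (see \cite{grigoryan}), and its second case is the integral formula used in \cite{oshikiri}.

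\begin{proposition}[Positive Ricci curvature]\label{prop:ricci}
A metric of positive Ricci curvature on $M$ is admissible.
\end{proposition}

\begin{proof}
Suppose that $\cL$ is a stable minimal lamination.

First assume $\cL\neq M$. Take $z\notin\cL$ and a point $x_0\in\cL$ nearest to $z$. Let $S$ be the leaf through $x_0$, replaced by its two-sided cover if necessary, with the unit normal $\nu$ which points toward $z$ at $x_0$. For $x\in S$ define
\begin{align}
\delta(x)=\inf\{t>0:\exp_x(t\nu)\in\cL\}\in[0,\infty].
\end{align}
The set $\{\delta>0\}$ contains $x_0$, and it is open and closed because plaques do not cross. Hence $\delta>0$ on $S$.

If $c>0$ is small and $\delta(x)<2c$, then on a ball of fixed radius about $x$ the graph of $\delta$ is a plaque. There $\delta$ and $0$ both solve the minimal graph equation. The Harnack inequality and Schauder estimates give $|\nabla\delta|+|\nabla^2\delta|\leq C\delta$ at $x$. After decreasing $c$, it follows from \eqref{eq:H} that
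\begin{align}\label{eq:gap}
\Delta\delta\leq-q\delta+C\delta^2<0\qquad\text{on }\{\delta<2c\}.
\end{align}
So $w=\min\{\delta,c\}$ is Lipschitz and superharmonic, with $|\nabla w|\leq Cw$.

On the set $\{(x,t):0<t<w(x)\}$ the map $(x,t)\mapsto\exp_x(t\nu)$ has Jacobian at least $1/2$ if $c$ is small. It is also at most two-to-one, since $x$ must be the foot of the short perpendicular from the image point to one of the two plaques adjacent to that point. Therefore $\int_Sw<\infty$. Let $\xi_R$ be compactly supported cutoff functions on $S$ which increase to $1$ and satisfy $|\nabla\xi_R|\leq1/R$. The nonnegative measure $-\Delta w$ satisfies
\begin{align}
\int_S\xi_R\,d(-\Delta w)=\int_S\la\nabla\xi_R,\nabla w\ra\leq\frac CR\int_Sw\to0
\end{align}
as $R\to\infty$. Thus $w$ is harmonic, and \eqref{eq:gap} forces $w\equiv c$. In particular $S$ has finite area. Stability now gives $\int_Sq\xi_R^2\leq|S|_g/R^2\to0$, which is impossible since $q>0$.

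Now assume $\cL=M$. The unit normal $\nu$ to the leaves can be chosen as a Lipschitz vector field on $M$. The identity
\begin{align}
\int_M\Ric(\nu,\nu)+\tr\big((\nabla\nu)^2\big)-(\divr\nu)^2=0
\end{align}
holds for smooth vector fields, and so for Lipschitz ones by approximation. Wherever $\nu$ is differentiable, $\nabla\nu$ takes values in $\nu^\perp$ and restricts there, up to sign, to the shape operator of the leaf. Hence $\divr\nu=0$ and $\tr((\nabla\nu)^2)=|A|^2$ almost everywhere. This again contradicts $\Ric>0$.
\end{proof}

\subsection{Compactness of stable laminations}

We now show that near an admissible metric, admissibility can only fail because of a closed stable hypersurface which is a graph over a minimal one.

\begin{proposition}[Compactness]\label{prop:compact}
Let $g$ be admissible, and let $g_k$ be metrics which converge tamely to $g$ and are not admissible. After passing to a subsequence, there are a closed connected embedded $g$-minimal hypersurface $\Gamma$ and functions $U_k\to0$ in $C^2(\Gamma)$ such that $\Gamma_{U_k}$ is minimal and stable for $g_k$.
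\end{proposition}

\begin{proof}
Let $\cL_k$ be a stable minimal lamination for $g_k$ and put $\Lambda_k=\sup_{\cL_k}|A|<\infty$. We claim that $\Lambda_k$ is bounded. Otherwise, along a subsequence with $\Lambda_k\to\infty$, choose $x_k\in\cL_k$ with $|A|(x_k)\geq\Lambda_k/2$ and dilate coordinates about $x_k$ by the factor $\Lambda_k$. Since $g_k$ is bounded in $C^2$, the rescaled metrics subconverge to a flat metric in $C^2$ on compact sets. The rescaled leaves through $x_k$, or their two-sided covers, satisfy $|A|\leq1$. By Remark \ref{rem:schauder} they subconverge in the pointed $C^2$ sense to a complete two-sided minimal immersion in $\R^{n+1}$. This limit is stable and has $|A|\geq1/2$ at its base point, contrary to Theorem \ref{thm:bernstein}.

Pass to a subsequence so that $\cL_k$ converges to a closed set $\cL$ in the Hausdorff distance. Each point of $\cL_k$ is the center of a plaque of fixed radius with uniformly bounded $C^2$ norm. So each point of $\cL$ is the center of a $g$-minimal disk of that radius which lies in $\cL$ and is a $C^2$ limit of plaques. Two such disks cannot cross, because plaques of $\cL_k$ do not. By the strong maximum principle they coincide near any common interior point. Hence $\cL$ is a minimal lamination for $g$, and by Lemma \ref{lem:finite} it is a closed embedded hypersurface.

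Let $\Gamma$ be a component of $\cL$, and fix a tubular neighborhood of $\Gamma$ whose closure meets no other component. For large $k$, the part of $\cL_k$ in this neighborhood is nonempty and compact. It is a union of graphs over balls of a fixed radius in $\Gamma$, and the $C^2$ norms of these graphs tend to zero. Its projection to $\Gamma$ is open and closed, hence onto. Let $U_k(y)$ be the largest height at which it meets the normal segment through $y$. As the local graphs do not cross, $U_k$ agrees with one of them near each point. Thus $\Gamma_{U_k}$ is a leaf of $\cL_k$ and $U_k\to0$ in $C^2$.
\end{proof}

\begin{corollary}[Openness]\label{cor:open}
Admissibility is an open condition on smooth metrics in the $C^2$ topology.
\end{corollary}

\begin{proof}
If $g_k\to g$ in $C^2$ in Proposition \ref{prop:compact}, the stability inequality passes from $\Gamma_{U_k}$ to $\Gamma$. This contradicts Lemma \ref{lem:finite}.
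\end{proof}

\section{The Model Problem}\label{sec:model}

Let $\Sigma$ be a closed connected minimal hypersurface. Suppose we multiply the area element by a weight which equals $\exp(\eps^2G(y,t))$ at the point $\exp_y(\eps t\nu)$. To leading order, the area of the graph of $\eps u$ is then $|\Sigma|_g+\eps^2J(u)$, where
\begin{align}\label{eq:J}
J(u)=\frac12Q(u)+\int_\Sigma G(y,u(y))\,dy.
\end{align}
We want $J$ to have $u=0$ as its only critical point, while $0$ fails to minimize $J$ in every member of a given family of small sets. From now on we fix an exponent $p_0>n$.

\begin{proposition}[Model problem]\label{prop:model}
Suppose that $\Sigma$ is unstable and that $L$ has trivial kernel. Let $\cD$ be a finite family of nonempty open subsets of $\Sigma$. There are constants $V>0$ and $T\geq1$ and a smooth function $G\colon\Sigma\times\R\to\R$ with the following properties.
\begin{enumerate}
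\item[(i)] $G(y,t)=\frac12Vt^2$ for $|t|\leq1$, and $\p_tG(y,t)=0$ for $|t|\geq2T$. The operator $-L+V$ has a negative eigenvalue.
\item[(ii)] The only solution $u\in W^{2,p_0}(\Sigma)$ of $-Lu+\p_tG(y,u)=0$ is $u=0$.
\item[(iii)] For every $D\in\cD$ there is $\varphi_D\in C_c^\infty(D)$ with $J(\varphi_D)<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $-\lambda$ be the negative eigenvalue of $-L$ which is closest to zero, and let $\mu$ be the smallest positive eigenvalue. Let $\phi$ be an eigenfunction for $-\lambda$ with $\|\phi\|_{L^2}=1$, and put $\sigma=\sgn\phi$. By unique continuation \cite{aronszajn}, the set $\{\phi\neq0\}$ is dense.

For each $D\in\cD$ choose a ball $D'\Subset D\cap\{\phi\neq0\}$ and a function $\varphi_D\in C_c^\infty(D)$ equal to $2\sigma$ on $D'$. Choose $\zeta\in C_c^\infty(\{\phi\neq0\};[0,1])$ equal to $1$ on all the balls $D'$. Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$, and a function $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. We define
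\begin{align}\label{eq:G}
G(y,t)=V\int_0^t\tau\,\chi(\tau/T)\,d\tau-K\zeta(y)\,\beta(\sigma(y)t),\qquad V=\lambda-\theta.
\end{align}
The constants $K>0$, $\theta\in(0,\lambda)$, and $T\geq1$ are chosen below, in this order, and the three choices are displayed in boxes. The function $G$ is smooth because $\sigma$ is locally constant near $\spt\zeta$. Property (i) holds for all choices, since $-\theta$ is an eigenvalue of $-L+V$.

Choose $K$ so that for every $D\in\cD$,
\begin{align}
\boxed{K\,|D'|_g>\frac12Q(\varphi_D)+\frac\lambda2\int_\Sigma\varphi_D^2.}
\end{align}
Since $G(y,\varphi_D)\leq\frac\lambda2\varphi_D^2-K1_{D'}$, this gives (iii) for all $\theta$ and $T$.

The equation in (ii) reads
\begin{align}\label{eq:EL}
-Lu+V\chi(u/T)\,u=F,\qquad\text{where }F=K\zeta\sigma\,\beta'(\sigma u).
\end{align}
Put $c_0=\min_{\spt\zeta}|\phi|>0$. For any function $u$, the corresponding $F$ satisfies
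\begin{align}\label{eq:F}
|F|\leq K\sup\beta',\qquad Fu\geq0,\qquad F\phi\geq c_0|F|,\qquad F=0\ \text{ on }\{|u|\leq1\}.
\end{align}

\begin{claim}
There is a constant $C_1$, independent of $\theta$ and $T$, such that $\|u\|_{L^\infty}\leq C_1\theta^{1/p_0}$ whenever $(-L+V)u=F$ and \eqref{eq:F} holds.
\end{claim}

In the proof of the claim, $C$ denotes constants which do not depend on $\theta$ or $T$. Let $\Pi$ be the $L^2$-orthogonal projection onto the eigenspace of $-\lambda$. We write $u=u_0+u_1$ with
\begin{align}
u_0=\Pi u=-\theta^{-1}\Pi F.
\end{align}
On the orthogonal complement of this eigenspace, the eigenvalues of $-L+V$ are bounded away from zero uniformly in $\theta$. Elliptic estimates therefore give
\begin{align}\label{eq:u1}
\|u_1\|_{L^\infty}\leq C\|F\|_{L^{p_0}}\leq C.
\end{align}
By \eqref{eq:F} we have $\|\Pi F\|_{L^2}\geq\int_\Sigma F\phi\geq c_0\|F\|_{L^1}$, and so
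\begin{align}
0\leq\int_\Sigma Fu=-\theta^{-1}\|\Pi F\|_{L^2}^2+\int_\Sigma Fu_1\leq-\theta^{-1}c_0^2\|F\|_{L^1}^2+\|F\|_{L^1}\|u_1\|_{L^\infty}.
\end{align}
It follows that $\|F\|_{L^1}\leq C\theta\|u_1\|_{L^\infty}$. This has two consequences. Since $\Pi$ has a bounded kernel,
\begin{align}
\|u_0\|_{L^\infty}\leq C\theta^{-1}\|F\|_{L^1}\leq C\|u_1\|_{L^\infty}.
\end{align}
Since $F$ and $u_1$ are bounded, we also have $\|F\|_{L^{p_0}}\leq C\|F\|_{L^1}^{1/p_0}\leq C\theta^{1/p_0}$. Inserting this in \eqref{eq:u1} proves the claim.

Choose $\theta\in(0,\lambda)$ so that
\begin{align}
\boxed{C_1\theta^{1/p_0}<1.}
\end{align}
If $W$ is a measurable function with $0\leq W\leq V$, then passing from $-L$ to $-L+W$ raises each eigenvalue by an amount between $0$ and $V$. Hence $-L+W$ has no eigenvalue in $(-\theta,\mu)$. (This is the non-resonance argument of Dolph \cite{dolph}.) We apply it with $W=V\chi(u/T)$. As $F$ is bounded, every solution of \eqref{eq:EL} is bounded in $L^2$, and then by elliptic estimates $\|u\|_{L^\infty}\leq C_2$ with $C_2$ independent of $T$. Choose
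\begin{align}
\boxed{T\geq\max\{1,C_2\}.}
\end{align}
For a solution of \eqref{eq:EL} we now have $\chi(u/T)\equiv1$, so the claim gives $|u|<1$. Then $F=0$ by \eqref{eq:F}, and $u=0$ because $-L+V$ is invertible. This proves (ii).
\end{proof}

\section{The Perturbation of the Metric}\label{sec:pert}

We remove local minimality for one compact class of hypersurfaces, and at one scale, at a time.

\begin{definition}[Property $(P_j)$]
A $C^1$ metric has \textbf{property $(P_j)$} if no minimal hypersurface $\Gamma\in\cC_j$ minimizes area in a ball $B(x,1/j)$ with $x\in\Gamma$.
\end{definition}

\begin{lemma}[Openness of $(P_j)$]\label{lem:Pj}
Property $(P_j)$ is open in the $C^1$ topology.
\end{lemma}

\begin{proof}
Let $g_k\to g$ in $C^1$. Suppose that $\Gamma_k\in\cC_j$ is $g_k$-minimal and minimizes $g_k$-area in $B(x_k,1/j)$, where $x_k\in\Gamma_k$. Along a subsequence, $\Gamma_k\to\Gamma\in\cC_j$ in $C^1$ and $x_k\to x\in\Gamma$. The first variation passes to the limit, so $\Gamma$ is $g$-minimal. A diffeomorphism $\Psi$ supported in a compact subset of $B(x,1/j)$ is supported in $B(x_k,1/j)$ for large $k$. Thus $|\Psi(\Gamma)|_g\geq|\Gamma|_g$, and $g$ does not have property $(P_j)$.
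\end{proof}

The rest of this section is devoted to the inductive step. The modulus $\omega$ is the one from Theorem \ref{thm:main}.

\begin{proposition}[Inductive step]\label{prop:step}
Let $g$ be a smooth, admissible, bumpy metric and let $j\in\mathbb{N}$. There are smooth functions $f_\eps$ on $M$, which tend to zero in $C^{1,\omega}$ and in $W^{2,p}$ for every $p<\infty$ as $\eps\to0^+$, such that for all small $\eps$ the metric $g_\eps=e^{2f_\eps/n}g$ is admissible and has property $(P_j)$.
\end{proposition}

\subsection{Definition of the perturbation}

The $g$-minimal members of $\cC_j$ form a compact set, and each of them is isolated. Indeed, if $\Sigma_U$ is minimal and $\|U\|_{C^1}$ is small, then \eqref{eq:H} and the invertibility of $L$ give $\|U\|_{W^{2,p_0}}\leq C\|U\|_{C^1}\|U\|_{W^{2,p_0}}$, so that $U=0$. Hence there are finitely many of them, say $\Sigma^1,\dots,\Sigma^m$. If there are none we take $f_\eps=0$. They are unstable by Lemma \ref{lem:finite}, and they may intersect one another.

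Cover each $\Sigma^i$ by a finite family $\cD_i$ of nonempty relatively open sets of $g_0$-diameter less than $1/(4j)$. Let $G_i$, $V_i$, $T_i$ be given by Proposition \ref{prop:model}, let $J_i$ be the functional \eqref{eq:J}, and put $T=\max_iT_i$. Choose $\rho>0$ so that the signed distance $d_i$ to $\Sigma^i$ and the nearest point projection $\pi_i$ are smooth on $\{|d_i|<2\rho\}$. With $\chi$ as in \eqref{eq:G}, we define for $2T\eps<\rho$
\begin{align}
f_\eps=\sum_{i=1}^mf_\eps^i,\qquad f_\eps^i=\eps^2\chi(d_i/\rho)\,G_i(\pi_i,d_i/\eps).
\end{align}

Outside the layer $N^i_\eps=\{|d_i|\leq2T\eps\}$ the function $G_i(\pi_i,d_i/\eps)$ does not depend on $\eps$. Consequently, with $C$ independent of $\eps$,
\begin{align}\label{eq:fbounds}
|f^i_\eps|\leq C\eps^2,\qquad|\nabla f^i_\eps|\leq C(\eps1_{N^i_\eps}+\eps^2),\qquad|\nabla^2f^i_\eps|\leq C(1_{N^i_\eps}+\eps^2).
\end{align}
On $\{|d_i|<\rho\}$ we have more precisely
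\begin{align}
\nabla f^i_\eps&=\eps\,\p_tG_i(\pi_i,d_i/\eps)\nabla d_i+O(\eps^2),\label{eq:grad}\\
\nabla^2f^i_\eps&=\p_t^2G_i(\pi_i,d_i/\eps)\,\nabla d_i\otimes\nabla d_i+O(\eps).\label{eq:hess}
\end{align}

By \eqref{eq:fbounds}, $g_\eps$ converges tamely to $g$ and $\|f_\eps\|_{W^{2,p}}\leq C_p\eps^{1/p}$. Moreover $|Df_\eps(x)-Df_\eps(x')|\leq C\min\{\eps,|x-x'|\}$. Since $\min\{\eps,r\}/\omega(r)\leq\eps/\omega(\eps)$ for all $r>0$, we get
\begin{align}
\|f_\eps\|_{C^{1,\omega}}\leq C\Big(\eps+\frac{\eps}{\omega(\eps)}\Big)\to0.
\end{align}
This is the only place where the hypothesis on $\omega$ is used.

\subsection{Minimal hypersurfaces of the perturbed metric}

Our first lemma says that a layer has no effect on the other minimal hypersurfaces.

\begin{lemma}[Thin intersections]\label{lem:thin}
Let $\Gamma\neq\Sigma^l$ be a closed connected embedded $g$-minimal hypersurface. Then the area of $\{y\in\Gamma:\dist_g(y,\Sigma^l)\leq r\}$ tends to zero as $r\to0^+$.
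\end{lemma}

\begin{proof}
We need only show that $\Gamma\cap\Sigma^l$ has zero area. Otherwise it has a point of density one in $\Gamma$. The two hypersurfaces are tangent there, and the height of $\Sigma^l$ over $\Gamma$ is a smooth function which vanishes to infinite order at that point. It solves a linear elliptic equation with smooth coefficients. By unique continuation \cite{aronszajn} the set of points of infinite order contact is open. It is also closed, so $\Gamma=\Sigma^l$.
\end{proof}

The second lemma shows that a minimal hypersurface near $\Sigma^i$ stays well inside the region $\{|d_i|\leq\eps\}$, and so away from the pits.

\begin{lemma}[Height estimate]\label{lem:height}
Let $\eps_k\to0^+$ and $U_k\to0$ in $C^2(\Sigma^i)$, and suppose that the graph of $U_k$ is minimal for $g_{\eps_k}$. Then $U_k/\eps_k\to0$ in $C^1(\Sigma^i)$.
\end{lemma}

\begin{proof}
Let $\nu_k$ be the unit normal of the graph. We regard functions on the graph as functions on $\Sigma^i$. By \eqref{eq:H} and \eqref{eq:fmin},
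\begin{align}\label{eq:graph}
-LU_k+\cR(U_k)+\la\nabla f_{\eps_k},\nu_k\ra=0.
\end{align}
The operator $L$ is invertible, $\|\cR(U_k)\|_{L^{p_0}}=o(1)\|U_k\|_{W^{2,p_0}}$, and $|\nabla f_{\eps_k}|\leq C\eps_k$. Hence $u_k=U_k/\eps_k$ is bounded in $W^{2,p_0}$. Any subsequence has a further subsequence which converges, weakly in $W^{2,p_0}$ and strongly in $C^1$, to some function $u$.

Divide \eqref{eq:graph} by $\eps_k$. The term $\cR(U_k)/\eps_k$ tends to zero in $L^{p_0}$. So does $\la\nabla f^l_{\eps_k},\nu_k\ra/\eps_k$ for $l\neq i$, by \eqref{eq:fbounds} and Lemma \ref{lem:thin}. By \eqref{eq:grad}, $\la\nabla f^i_{\eps_k},\nu_k\ra/\eps_k$ converges uniformly to $\p_tG_i(y,u)$. Thus $-Lu+\p_tG_i(y,u)=0$, and $u=0$ by Proposition \ref{prop:model}(ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
We have already shown that $f_\eps\to0$ in the stated norms.

Suppose that $g_{\eps_k}$ is not admissible for some sequence $\eps_k\to0^+$. Let $\Gamma$ and $U_k$ be given by Proposition \ref{prop:compact}, and let $\nu_k$ be the unit normal of $\Gamma_{U_k}$. Put $V=V_i$ if $\Gamma=\Sigma^i$, and $V=0$ if $\Gamma$ is none of the $\Sigma^i$.

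If $\Sigma^l\neq\Gamma$, then $\nabla^2f^l_{\eps_k}(\nu_k,\nu_k)\to0$ in $L^1(\Gamma)$ by \eqref{eq:fbounds} and Lemma \ref{lem:thin}. If $\Sigma^i=\Gamma$, then $|U_k|\leq\eps_k$ for large $k$ by Lemma \ref{lem:height}. In that case $\nabla^2f^i_{\eps_k}(\nu_k,\nu_k)\to V_i$ uniformly, by \eqref{eq:hess} and Proposition \ref{prop:model}(i). Passing to the limit in the stability inequality \eqref{eq:fstab} for $\Gamma_{U_k}$, we find
\begin{align}
Q(\varphi)+V\int_\Gamma\varphi^2\geq0\qquad\text{for all }\varphi\in C^\infty(\Gamma),
\end{align}
where $Q$ is the index form of $\Gamma$. This contradicts Proposition \ref{prop:model}(i) if $\Gamma=\Sigma^i$, and Lemma \ref{lem:finite} otherwise. So $g_\eps$ is admissible for small $\eps$.

Suppose next that $g_{\eps_k}$ does not have property $(P_j)$ for some sequence $\eps_k\to0^+$. Then there are $g_{\eps_k}$-minimal hypersurfaces $\Gamma_k\in\cC_j$ and points $x_k\in\Gamma_k$ such that $\Gamma_k$ minimizes $g_{\eps_k}$-area in $B(x_k,1/j)$. Along a subsequence, $\Gamma_k$ converges to a $g$-minimal member $\Sigma^i$ of $\cC_j$, and $x_k\to x\in\Sigma^i$. By Remark \ref{rem:schauder} and Lemma \ref{lem:height}, $\Gamma_k$ is the graph of $\eps_ku_k$ with $u_k\to0$ in $C^1$.

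Choose $D\in\cD_i$ containing $x$, and let $\varphi=\varphi_D$. Choose $\rho'\in(0,\rho)$ so small that $\{\pi_i\in D,\ |d_i|<2\rho'\}\subset B(x,1/(2j))$. In the coordinates $(y,s)=(\pi_i,d_i)$ define
\begin{align}
\Psi_k(y,s)=\big(y,\,s+\eps_k\varphi(y)\chi(s/\rho')\big).
\end{align}
For large $k$ this is a diffeomorphism supported in a compact subset of $B(x_k,1/j)$, and $\Psi_k(\Gamma_k)$ is the graph of $\eps_k(u_k+\varphi)$.

For $u$ in a bounded subset of $C^1(\Sigma^i)$, the estimates \eqref{eq:area} and \eqref{eq:fbounds} give
\begin{align}\label{eq:expand}
|\Sigma^i_{\eps u}|_{g_\eps}=|\Sigma^i|_g+\eps^2J_i(u)+\sum_{l\neq i}\int_{\Sigma^i}f^l_\eps\big(\exp_y(\eps u\nu)\big)\,dy+O(\eps^3).
\end{align}
Let $l\neq i$. When $u_k$ is replaced by $u_k+\varphi$, the point $\exp_y(\eps_ku\nu)$ moves a distance at most $C\eps_k$. By \eqref{eq:fbounds}, the integrand then changes by $O(\eps_k^2)$ at points $y$ within distance $C\eps_k$ of $\Sigma^l$, and by $O(\eps_k^3)$ at all other points. By Lemma \ref{lem:thin} the integral changes by $o(\eps_k^2)$. Since $J_i(u_k)\to J_i(0)=0$, it follows from \eqref{eq:expand} that
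\begin{align}
|\Psi_k(\Gamma_k)|_{g_{\eps_k}}-|\Gamma_k|_{g_{\eps_k}}=\eps_k^2\big(J_i(\varphi)+o(1)\big).
\end{align}
By Proposition \ref{prop:model}(iii) this is negative for large $k$, a contradiction.
\end{proof}

\section{Non-Existence of Closed Local Minimizers}\label{sec:iter}

We can now carry out the iteration.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct smooth functions $h_0=0,h_1,h_2,\dots$ and numbers $r_1,r_2,\ldots>0$ such that, for $j\geq1$,
\begin{enumerate}
\item[(a)] the metric $e^{2h_j}g_0$ is admissible;
\item[(b)] the metric $e^{2h}g_0$ has property $(P_j)$ whenever $\|h-h_j\|_{C^1}\leq r_j$;
\item[(c)] $\|h_j-h_{j-1}\|_{C^{1,\omega}}+\|h_j-h_{j-1}\|_{W^{2,j}}\leq2^{-j}\min\{\eta/2,r_1,\dots,r_{j-1}\}$.
\end{enumerate}
The metric $g_0$ is admissible by Proposition \ref{prop:ricci}. Suppose that $e^{2h_{j-1}}g_0$ is admissible. By Theorem \ref{thm:bumpy} and Corollary \ref{cor:open}, an arbitrarily $C^\infty$-small conformal change makes it bumpy and keeps it admissible. We apply Proposition \ref{prop:step} to the resulting metric. If both changes are small enough, we obtain a function $h_j$ which satisfies (a) and (c) and for which $e^{2h_j}g_0$ has property $(P_j)$. Lemma \ref{lem:Pj} then provides $r_j$.

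By (c), the sequence $h_j$ converges in $C^{1,\omega}$ and in every $W^{2,p}$ to a function $h$ with $\|h\|_{C^{1,\omega}}<\eta$ and $\|h-h_j\|_{C^1}\leq r_j$ for all $j\geq 1$. By (b), the metric $g=e^{2h}g_0$ has property $(P_j)$ for every $j$. By the Sobolev embedding it is of class $C^{1,\alpha}$ for every $\alpha<1$.

(i) Suppose that a closed embedded $g$-minimal hypersurface minimizes area in a neighborhood of one of its points $x$. Its component $\Gamma$ through $x$ is minimal and of class $C^2$. For all large $j$ we therefore have $\Gamma\in\cC_j$, and $\Gamma$ minimizes area in $B(x,1/j)$. This contradicts $(P_j)$.

(ii) Let $\Gamma$ be a closed locally area-minimizing hypersurface. By Theorem \ref{thm:simmons} it is a closed embedded $C^1$ hypersurface. Near each of its points, $\Gamma=\p E$ for a perimeter minimizer $E$. Comparing $E$ with its images under diffeomorphisms shows that $\Gamma$ minimizes area near each of its points. In particular $\Gamma$ is minimal, and this contradicts (i).

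(iii) Since $H_1(M;\Z_2)=0$, the manifold $M$ is orientable and $H_n(M;\Z)\cong H^1(M;\Z)=0$. Every integral $n$-cycle is thus a sum of boundaries of nested sets $E_k$ of finite perimeter, and its mass measure is the sum of their perimeter measures \cite[\S27]{simon}. If the cycle is locally mass-minimizing, this additivity shows that every $E_k$ is locally perimeter-minimizing. If the cycle is nonzero, some $\p E_k$ is nonempty, which contradicts (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
If $H_1(M;\Z_2)=0$, Theorem \ref{thm:main} gives a metric of class $C^{1,\alpha}$ with no closed locally area-minimizing hypersurface.

Suppose that $H_1(M;\Z_2)\neq0$ and that $g$ is H\"older continuous. Then $M$ has a connected double cover $\widetilde M$, with deck transformation $\iota$. Consider the sets $E\subset\widetilde M$ of finite perimeter for which $\iota(E)=\widetilde M\setminus E$ up to a null set. This class is nonempty and closed under $L^1$ convergence. By compactness and lower semicontinuity of the perimeter (see \cite[Section 3]{simmons}), it contains a set $E$ of least perimeter for the lifted metric. Since $E$ has half of the volume and $\widetilde M$ is connected, $\p E$ is nonempty. A modification of $E$ in a small ball $B$ can be matched by the complementary modification in $\iota(B)$, so $E$ minimizes perimeter in small balls. The set $\p E$ is invariant under $\iota$, and its projection to $M$ is a closed locally area-minimizing hypersurface.
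\end{proof}

\section{Sharpness of the Modulus of Continuity}\label{sec:sharp}

Theorem \ref{thm:sharp} follows from two standard arguments, which we include in order to keep track of the regularity they require.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By \cite{pitts, schoensimon}, the metric $g_0$ has a closed embedded minimal hypersurface $\Sigma$. It is two-sided, and its Jacobi operator $L=\Delta+q$ is invertible. Put $\tau=\|g-g_0\|_{C^1}$. The mean curvature with respect to $g$ of the $g_0$-graph $\Sigma_U$ has the form
\begin{align}\label{eq:quasi}
H_g(U)=-a_g^{rs}(y,U,\nabla U)\nabla_{rs}U+b_g(y,U,\nabla U).
\end{align}
The coefficients $a_g$ and $b_g$ are continuous and differ from those of $g_0$ by $O(\tau)$. Moreover $a_{g_0}(y,0,0)$ is the inverse of the induced metric, and $b_{g_0}(y,t,\xi)=-qt+O(t^2+|\xi|^2)$.

Given $v$ with $\|v\|_{C^1}\leq\sqrt\tau$, consider the linear equation
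\begin{align}
-a_g^{rs}(y,v,\nabla v)\nabla_{rs}U-qU=-b_g(y,v,\nabla v)-qv.
\end{align}
The operator on the left differs from $-L$ by $O(\sqrt\tau)$ as a map $W^{2,p_0}\to L^{p_0}$, and the right-hand side is $O(\tau)$. For small $\tau$ there is thus a unique solution, and $\|U\|_{W^{2,p_0}}\leq C\tau$. The map $v\mapsto U$ is continuous and compact, and it sends the closed ball of radius $\sqrt\tau$ in $C^1(\Sigma)$ into itself. By Schauder's theorem it has a fixed point. The graph $\Gamma$ of this fixed point is a closed embedded $g$-minimal hypersurface.

Now suppose that $g\in C^{1,1}$. In coordinates near any of its points, $\Gamma$ is the graph of a $C^2$ function $u(z)$, with the point lying over $z=0$. The mean curvature operator again has the form \eqref{eq:quasi}, now with locally Lipschitz coefficients. For $K\geq1$ let $\psi=1-K|z|^2$ on the disk $\{|z|<1/(2K)\}$, so that $1/2\leq\psi\leq1$ and $|D\psi|\leq1$. For small $|t|$,
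\begin{align}
H_g(u+t\psi)=H_g(u+t\psi)-H_g(u)=2Kt\,\tr a_g+O(|t|),
\end{align}
where the error term is uniform in $K$. We fix $K$ so large that $t\,H_g(u+t\psi)\geq0$.

The graphs of $u+t\psi$ foliate a neighborhood $W$ of the point. Their upward unit normal $X$ is a $C^1$ vector field, with $\divr_gX\geq0$ above $\Gamma$ and $\divr_gX\leq0$ below $\Gamma$. Let $E$ be the subgraph of $u$. If $E\Delta F\Subset W$, the divergence theorem gives
\begin{align}
P_g(F;W)-P_g(E;W)\geq\int_{F\setminus E}\divr_gX-\int_{E\setminus F}\divr_gX\geq0.
\end{align}
Hence $\Gamma$ is locally area-minimizing.
\end{proof}

\end{document}
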